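\documentclass[11pt]{article}
\usepackage[a4paper,width=147mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,parskip,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem*{cor*}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\linn}{\mathcal D}
\newcommand{\OO}{\mathcal O}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\til}{\widetilde}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Tor}{Tor}

\title{Virtual fibering beyond $L^2$-Betti numbers}
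\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a hyperbolic, virtually special group that is $L^2$-acyclic over every field, although no subgroup of finite index maps onto $\ZZ$ with kernel of type $\FP_2$. The mechanism is that the twisted $L^2$-Euler characteristic can depend on the coefficient field. For odd-dimensional aspherical manifolds, this dependence turns out to be exactly what separates rational from integral fibering in the middle degree. We also prove a Bestvina--Brady theorem for hyperbolic groups that holds in all subgroups of finite index at once. It gives subgroups of hyperbolic groups that are of type $\FP$ but not finitely presented, and it shows that virtual fibering with finitely presented kernel is undecidable.
\end{abstract}

\section*{Introduction}

The twisted $L^2$-Euler characteristic of Friedl and L\"uck~\cite{FL} extends the Thurston norm beyond dimension three, and on a fibered class it returns the Euler characteristic of the fiber. Chen~\cite{Chen} gave an algorithm to compute it, with a view to studying fibrations of higher-dimensional manifolds, such as the hyperbolic $5$-manifolds of Italiano, Martelli and Migliorini~\cite{IMM}. Since then, there has been progress on its concentration in the middle degree~\cite{Chen2} and on its convexity~\cite{JKS}, and fibered hyperbolic $7$-manifolds have been found~\cite{Guo}. Behind this work lies the question of whether $L^2$-invariants can tell when a space virtually fibers over the circle.

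Call an epimorphism from a finite-index subgroup of $G$ onto $\ZZ$ a \emph{virtual character} of $G$. Building on Agol's criterion for $3$-manifolds~\cite{Agol}, Kielak~\cite{Kielak} proved that an infinite, finitely generated RFRS group has a virtual character with finitely generated kernel exactly when its first $L^2$-Betti number vanishes. Fisher~\cite{Fisher} extended this to type $\FP_k$ over any field. Fisher, Italiano and Kielak~\cite{FIK} treated all fields at once: if the $L^2$-Betti numbers vanish in every characteristic, then a single kernel is of type $\FP$ over every field.

The fundamental group of an actual fiber has two further properties: it is of type $\FP$ over $\ZZ$, and it is finitely presented. These are the remaining steps in the algebraic approach to virtual fibering (see~\cite{IMN}), and the motivating question of~\cite{FIK} is whether homological invariants control them. We show that each step can fail, even for hyperbolic special groups.

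\begin{thm*}[Theorem~\ref{thm:A}]
There is a torsion-free, hyperbolic, virtually compact special group that is $L^2$-acyclic over every field and has no virtual character with kernel of type $\FP_2$ over $\ZZ$.
\end{thm*}

Thus the theorems of Kielak and Fisher have no integral version. The second step is governed by the following analog of the Bestvina--Brady theorem~\cite{BB}.

\begin{thm*}[Theorem~\ref{thm:B}]
From a finite connected $2$-complex $A$ one can effectively construct a torsion-free, hyperbolic, virtually compact special group $G_A$ such that:
\begin{enumerate}[label=(\arabic*)]
\item if $A$ is acyclic, then $G_A$ has a virtual character with kernel of type $\FP$ over $\ZZ$;
\item $G_A$ has a virtual character with finitely presented kernel if and only if $A$ is simply connected.
\end{enumerate}
\end{thm*}

\begin{cor*}
Some hyperbolic group has a subgroup of type $\FP$ that is not finitely presented. No algorithm decides whether a hyperbolic, virtually compact special group has a virtual character with finitely presented kernel.
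\end{cor*}

The first theorem rests on an invariant finer than the $L^2$-Betti numbers. The twisted $L^2$-Euler characteristic can be defined over any field, and for a fibered class it cannot depend on the field. In the middle degree of a manifold, the converse holds.

\begin{thm*}[Theorem~\ref{thm:crit}]
Let $M$ be a closed orientable aspherical $(2m+1)$-manifold whose fundamental group is residually torsion-free nilpotent. Let $\phi\colon\pi_1(M)\twoheadrightarrow\ZZ$ have kernel of type $\FP$ over $\QQ$ and of type $\FP_{m-1}$ over $\ZZ$. Then the kernel is of type $\FP$ over $\ZZ$ if and only if the twisted $L^2$-Euler characteristic of $\phi$ is defined, and is the same, over all prime fields.
\end{thm*}

In dimension $5$ the hypothesis on $\FP_{m-1}$ is automatic. Our counterexamples give compact aspherical manifolds with boundary, and also closed manifolds, that do not virtually fiber (Corollary~\ref{cor:mfd}). They do \emph{not} give closed aspherical manifolds, and for those the question of~\cite{FIK} remains open.

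Our construction draws on several earlier ideas.
\begin{itemize}
\item \textbf{Groups modeled on a complex.} In a right-angled Artin group, every simplex carries an $L^2$-acyclic subgroup, so the homology of the defining complex is what remains. This underlies~\cite{BB} and the computations of homology growth in~\cite{AOS,FHL}. We replace the chain $\ZZ<\ZZ^2<\ZZ^3$ by a chain of fibered hyperbolic groups ending with a group from~\cite{IMM}.
\item \textbf{Exotic finiteness properties.} Kropholler and Vigolo~\cite{KV} found subgroups of hyperbolic groups of type $\FP_2$ that are not finitely presented; we know of no earlier example of type $\FP$. Groups that are $\FP_2$ over all fields but not over $\ZZ$ appear in~\cite{Krop}. The main additional difficulty here is to control every character of every finite-index subgroup.
\item \textbf{Matrix expansion.} The fibering criterion compares, in different characteristics, the expanded matrices of Oki~\cite{Oki} on which Chen's algorithm is based.
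\end{itemize}

\subsection*{Structure of the paper}
Section~1 collects the background on characters and $L^2$-Betti numbers. In Section~2 we define the twisted $L^2$-Euler characteristic over a field and prove the fibering criterion. Section~3 produces a triangle of fibered hyperbolic groups, and Section~4 glues copies of it along a $2$-complex. The main examples are in Section~5, and Section~6 discusses what is left open.

\section{Preliminaries}

Finiteness properties are over $\ZZ$ unless another ring is named. Coefficient modules for homology are right modules.

\subsection{Characters and their kernels}
Let $\Gamma$ act freely and cocompactly on a contractible complex $X$, and let $\phi\colon\Gamma\to\RR$ be a non-zero character. Choose a continuous \emph{height function} $f\colon X\to\RR$ with $f(\gamma x)=f(x)+\phi(\gamma)$. One writes $\phi\in\Sigma^1(\Gamma)$ if there is $c\ge0$ such that, for all $a$, any two points of $\{f\ge a\}$ are joined in $\{f\ge a-c\}$. One writes $\phi\in\Sigma^2(\Gamma)$ if, in addition, every loop in $\{f\ge a\}$ contracts in $\{f\ge a-c\}$.

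For a ring $R$, the \emph{Novikov ring} $\widehat{R\Gamma}^{\phi}$ consists of the formal sums whose support meets each set $\{\phi\le a\}$ in a finite set.

\begin{thm}[{\cite{BNS,BR,Renz}, \cite[Theorem~5.3]{Fisher}}]\label{thm:sigma}
Let $\phi\colon\Gamma\to\ZZ$ be non-zero, with kernel $K$.
\begin{enumerate}[label=(\arabic*)]
\item $K$ is finitely generated if and only if $\pm\phi\in\Sigma^1(\Gamma)$, and finitely presented if and only if $\pm\phi\in\Sigma^2(\Gamma)$.
\item $K$ is of type $\FP_k$ over $R$ if and only if $H_i(\Gamma;\widehat{R\Gamma}^{\pm\phi})=0$ for all $i\le k$.
\item Each of these properties persists for all rational characters close to $\phi$, and under restriction to subgroups of finite index.
\end{enumerate}
\end{thm}

The vanishing in (2) amounts to a partial chain contraction. It is therefore inherited by any ring that receives a homomorphism from the Novikov ring.

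\subsection{$L^2$-Betti numbers over a field}
A \emph{compact special} group is the fundamental group of a compact special cube complex~\cite{HW}. Such a group embeds in a right-angled Artin group, so it is RFRS~\cite{Agol} and residually torsion-free nilpotent.

Let $\Gamma$ be residually torsion-free nilpotent and let $\FF$ be a field. Then $\Gamma$ is bi-orderable, and we write $\linn_\FF(\Gamma)$ for the division closure of $\FF\Gamma$ in its Malcev--Neumann skew field. This is the Hughes-free skew field of $\FF\Gamma$. By Jaikin-Zapirain~\cite{JZ} it is \emph{universal}: no homomorphism from $\FF\Gamma$ to a skew field gives a matrix larger rank.

The \emph{$L^2$-Betti numbers over $\FF$} are the dimensions of $H_i(\Gamma;\linn_\FF(\Gamma))$; over $\QQ$ they are the usual ones. They are multiplicative in the index, so they are also defined for virtually special groups. They all vanish if some character has kernel of type $\FP$ over $\FF$~\cite[Lemma~6.3, Theorem~6.4]{Fisher}. We need the converse in the following form.

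\begin{thm}[{\cite[Theorem~5.2]{Kielak}}]\label{thm:kielak}
Let $\Gamma$ be finitely generated and RFRS, and let $C_*$ be a finite free $L^2$-acyclic $\QQ\Gamma$-chain complex. There are a finite-index subgroup $\Gamma'$ and an open set $U=-U\subset H^1(\Gamma';\RR)$, whose closure contains $H^1(\Gamma;\RR)$, such that $\widehat{\QQ\Gamma'}^{\psi}\otimes_{\QQ\Gamma'}C_*$ is acyclic for all $\psi\in U$.
\end{thm}

\begin{lemma}\label{lem:generic}
Let $G$ be finitely generated and virtually RFRS, and let $\mathcal P$ be a finite family of $L^2$-acyclic subgroups of type $\mathrm F$. Let $\phi$ be a character of a finite-index subgroup $\Gamma$. Then there is $\Gamma'<\Gamma$ of finite index on which $\phi$ is a limit of rational characters $\psi$ with the following property: for all $P\in\mathcal P$ and $g\in G$, the restriction of $\psi$ to $\Gamma'\cap gPg^{-1}$ is non-zero and has kernel of type $\FP$ over $\QQ$.
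\end{lemma}
\begin{proof}
We may assume that $\Gamma$ is RFRS. Induce a finite free resolution of $\QQ$ from each $P$ to $G$, take the direct sum, and restrict to $\Gamma$. This complex is $L^2$-acyclic, so Theorem~\ref{thm:kielak} applies. Over $\Gamma'$ it splits into complexes induced from the groups $P'=\Gamma'\cap gPg^{-1}$.

The Novikov ring of $P'$ is a direct summand of that of $\Gamma'$ as a $P'$-module. Hence $H_*(P';\widehat{\QQ P'}^{\pm\psi})=0$ for $\psi\in U$. Degree $0$ shows that $\psi|_{P'}\ne0$, and Theorem~\ref{thm:sigma} gives the rest.
\end{proof}

\section{The twisted $L^2$-Euler characteristic over a field}

In this section, $\Gamma$ is a residually torsion-free nilpotent group of type $\mathrm F$, and $C_*$ is the chain complex of the universal cover of a finite classifying space. We fix $\phi\colon\Gamma\twoheadrightarrow\ZZ$ with kernel $K$, and $u\in\Gamma$ with $\phi(u)=1$.

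\begin{defin}
If $\Gamma$ is $L^2$-acyclic over $\FF$, we set
\[
\chi^{(2)}(\Gamma;\phi;\FF)=\sum_i(-1)^i\dim_{\linn_\FF(K)}H_i(K;\linn_\FF(K)),
\]
and we extend this to multiples of $\phi$ by homogeneity.
\end{defin}

The homology groups in this formula are those of $\linn_\FF(K)[u^{\pm1}]\otimes C_*$. The coefficient ring is a principal ideal domain with skew field of fractions $\linn_\FF(\Gamma)$, so the dimensions are all finite exactly when $\Gamma$ is $L^2$-acyclic over $\FF$. For $\FF=\QQ$ we recover the invariant of~\cite{FL,Chen}.

\subsection{Orders of determinants}
Let $R_+=\ZZ K((u))$ and $R_-=\ZZ K((u^{-1}))$ be the integral Novikov rings of $\pm\phi$. For an $r\times r$ matrix $B$ over $R_+$, let $\ord_\FF B$ be the $u$-adic valuation of its Dieudonn\'e determinant over $\linn_\FF(K)((u))$, or $+\infty$ if $B$ is singular there. Over $R_-$ we use $u^{-1}$ instead.

Suppose that $B$ has entries in $\ZZ K[[u]]$, and let $\Omega_\mu(B)$ be the matrix over $\ZZ K$ of right multiplication by $B$ on $(\ZZ K[[u]]/u^\mu)^r$. The Smith normal form over $\linn_\FF(K)[[u]]$ gives the formula behind matrix expansion~\cite{Oki,Chen}:
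\begin{equation}\label{eq:oki}
\ord_\FF B=\lim_{\mu\to\infty}\big(\mu r-\rk_{\linn_\FF(K)}\Omega_\mu(B)\big).
\end{equation}

\begin{lemma}\label{lem:ord}
Let $B$ be a square matrix over $R_+$.
\begin{enumerate}[label=(\arabic*)]
\item $\ord_{\FF_p}B\ge\ord_\QQ B$ for every prime $p$.
\item If $B$ is invertible over $R_+$, then equality holds for every $p$.
\item If $B$ is invertible over $\QQ K((u))$ and equality holds for every $p$, then $B$ is invertible over $R_+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Multiplying by a power of $u$, we may assume that the entries lie in $\ZZ K[[u]]$. Fix a bi-order on $\Gamma$, and let $\OO$ be the $p$-adic completion of the ring of integral Malcev--Neumann series on $K$. Then $\OO/p$ is the Malcev--Neumann skew field over $\FF_p$. So $\OO$ is a noncommutative discrete valuation ring with uniformizer $p$, on which $u$ acts by conjugation. For any matrix over $\ZZ K$ we have
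\begin{equation}\label{eq:ranks}
\rk_{\linn_{\FF_p}(K)}\ \le\ \rk_{\OO[1/p]}\ \le\ \rk_{\linn_\QQ(K)},
\end{equation}
the second inequality by universality. With~\eqref{eq:oki} this gives (1). Applying (1) to $B$ and to $B^{-1}$ gives (2).

For (3), choose $k$ such that $u^kB^{-1}$ has entries in $\QQ K[[u]]$. For large $\mu>k$, the three ranks of $\Omega_\mu(B)$ in~\eqref{eq:ranks} coincide. The cokernel of $\Omega_\mu(B)$ over $\OO$ is then free. The rows of $u^kI$ vanish in this cokernel once $p$ is inverted, so they vanish already over $\OO$. This means that
\[
u^kI=XB+u^\mu Y
\]
for some matrices $X,Y$ over $\OO[[u]]$. Since $I-u^{\mu-k}Y$ is invertible, $B$ has a left inverse over $\OO((u))$. Comparing inverses in $\OO[1/p]((u))$, we see that the coefficients of $B^{-1}$ lie in $\QQ K\cap\OO=\ZZ_{(p)}K$. This holds for all $p$, so they lie in $\ZZ K$.
\end{proof}

\subsection{A fibering criterion}

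\begin{lemma}\label{lem:formula}
Suppose that, for each sign, $R_\pm\otimes C_*$ is homotopy equivalent to a complex given by a square matrix $B_\pm$ from degree $m+1$ to degree $m$. Then there is a constant $c$ such that, for every prime field $\FF$ over which $\Gamma$ is $L^2$-acyclic,
\[
\chi^{(2)}(\Gamma;\phi;\FF)=(-1)^{m+1}(\ord_\FF B_++\ord_\FF B_-)+c.
\]
\end{lemma}
\begin{proof}
Let $\tau$ be the torsion of the based acyclic complex $\linn_\FF(\Gamma)\otimes C_*$. Diagonalize the differentials over $\linn_\FF(K)[u^{\pm1}]$. Up to a monomial, $\tau$ is then an alternating product $\prod_i p_i^{(-1)^i}$, where $p_i$ is a Laurent polynomial of degree $\dim H_i(K;\linn_\FF(K))$. The $u$-adic and $u^{-1}$-adic valuations of a Laurent polynomial add up to minus its degree. Hence the two valuations of $\tau$ add up to $-\chi^{(2)}(\Gamma;\phi;\FF)$.

On the other hand, over $\linn_\FF(K)((u^{\pm1}))$ the element $\tau$ is $(\det B_\pm)^{(-1)^m}$ times the torsion of the given homotopy equivalence. The latter is represented by an invertible matrix over $R_\pm$, whose order does not depend on $\FF$ by Lemma~\ref{lem:ord}(2).
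\end{proof}

If $K$ is of type $\FP$, we can take $B_\pm$ to be empty. This gives the obstruction.

\begin{prop}\label{prop:obstr}
If $K$ is of type $\FP$, then $\chi^{(2)}(\Gamma;\phi;\FF)$ is defined and is the same for all prime fields $\FF$. \qed
\end{prop}

\begin{thm}\label{thm:crit}
Let $\Gamma=\pi_1(M)$, where $M$ is a closed orientable aspherical $(2m+1)$-manifold. Suppose that $K$ is of type $\FP$ over $\QQ$ and of type $\FP_{m-1}$ over $\ZZ$. Then $K$ is of type $\FP$ if and only if $\chi^{(2)}(\Gamma;\phi;\FF_p)$ is defined and equal to $\chi^{(2)}(\Gamma;\phi;\QQ)$ for every prime $p$.
\end{thm}
\begin{proof}
One implication is Proposition~\ref{prop:obstr}. For the other, Theorem~\ref{thm:sigma} shows that the homology of $R_\pm\otimes C_*$ vanishes in degrees below $m$. Poincar\'e duality exchanges $R_+$ and $R_-$, so the cohomology vanishes in degrees above $m+1$.

Splitting off contractible summands at both ends leaves a complex of stably free modules in degrees $m+1$ and $m$. After stabilization it is given by a matrix $B_\pm$. This matrix is invertible over the rational Novikov ring, and in particular square.

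By Lemma~\ref{lem:formula} and Lemma~\ref{lem:ord}(1), the equality of Euler characteristics forces $\ord_{\FF_p}B_\pm=\ord_\QQ B_\pm$ for both signs and all $p$. By Lemma~\ref{lem:ord}(3), both matrices are invertible over the integral Novikov rings, and Theorem~\ref{thm:sigma} applies.
\end{proof}

\begin{remark}
Suppose also that $M$ is smooth, $m\ge3$, $\Gamma$ is compact special and $K$ is finitely presented. The Whitehead group of $\Gamma$ vanishes~\cite{BL}, so by Farrell's theorem~\cite{Farrell} the criterion decides whether $\phi$ is induced by a fibration $M\to S^1$.
\end{remark}

\section{A triangle of fibered hyperbolic groups}

We now build a hyperbolic substitute for $\ZZ^3$ with its coordinate subgroups. Throughout, $\{i,j,k\}=\{1,2,3\}$.

\begin{prop}\label{prop:block}
There is a torsion-free, hyperbolic, virtually compact special group $H$, with subgroups $Z_i=\langle z_i\rangle\simeq\ZZ$ and $E_{ij}\supset Z_i,Z_j$, such that:
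\begin{enumerate}[label=(\arabic*)]
\item $H$ maps onto $\ZZ$ with kernel of type $\mathrm F$;
\item each $E_{ij}$ is the fundamental group of a closed hyperbolic $3$-manifold;
\item $Z_i*Z_j\to E_{ij}$ is injective, and its image is malnormal in $E_{ij}$ and undistorted in $H$;
\item the colimit $T$ of the six groups $Z_i$, $E_{ij}$ injects into $H$, with malnormal and undistorted image.
\end{enumerate}
\end{prop}

Here $T$ is obtained from the free group $F=Z_1*Z_2*Z_3$ by amalgamating each $E_{ij}$ along $F_{ij}=Z_i*Z_j$.

\subsection{Three subspaces of $\HH^5$}
By~\cite{IMM}, there is a torsion-free subgroup $\Lambda$ of finite index in $\mathrm O^+(5,1;\ZZ)$ such that $\HH^5/\Lambda$ has toric cusps and fibers over the circle. The group $\Lambda$ is commensurable with the reflection group of a right-angled polytope, so it is virtually compact special.

In $\QQ^{5,1}$, the vectors $e_1,e_2,e_3,e_4+e_5+3e_6$ span a subspace with form $\langle1,1,1,-7\rangle$, which is anisotropic over $\QQ_2$. Choose in it three pairwise complementary rational planes of signature $(1,1)$. The signature and the anisotropy over $\QQ_2$ are open conditions. By weak approximation, we can therefore perturb the planes to rational planes $L_1,L_2,L_3$ of signature $(1,1)$ such that
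\[
\QQ^{5,1}=L_1\oplus L_2\oplus L_3,\qquad L_i\oplus L_j\ \text{is anisotropic of signature }(3,1).
\]
These define geodesics $\ell_i$ and $3$-dimensional subspaces $\Pi_{ij}$ of $\HH^5$, with
\[
\partial\Pi_{ij}\cap\partial\Pi_{ik}=\partial\ell_i,\qquad\partial\Pi_{ij}\cap\partial\ell_k=\varnothing.
\]
The elements of $\Lambda$ that fix $(L_i\oplus L_j)^\perp$ pointwise form a cocompact lattice $E^0_{ij}$ on $\Pi_{ij}$. Those that fix $L_i^\perp$ pointwise include a translation along $\ell_i$, which lies in both $E^0_{ij}$ and $E^0_{ik}$.

\begin{lemma}\label{lem:comb}
Inside any given finite-index subgroups of the $E^0_{ij}$, there are finite-index subgroups $E_{ij}$ and translations $z_i\in E_{ij}\cap E_{ik}$ along $\ell_i$ with the following properties. The group $\langle z_i,z_j\rangle$ is free, convex cocompact and malnormal in $E_{ij}$. The map $T\to\Lambda$ is injective, with convex cocompact image.
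\end{lemma}
\begin{proof}
Take disjoint compact neighborhoods $U_i$ of $\partial\ell_i$ in $\partial\HH^5$ with $U_k\cap\partial\Pi_{ij}=\varnothing$. Choose $z_i$ in the given subgroups so that every non-trivial power of $z_i$ maps the complement of $U_i$ into $U_i$. Then $F$ is a Schottky group. Let $S$ and $S_{ij}$ be the limit sets of $F$ and $F_{ij}$, and let $C$ and $C_{ij}$ be their convex hulls.

Every point of $S\setminus S_{ij}$ has an $F_{ij}$-translate in $U_k$, so $S\cap\partial\Pi_{ij}=S_{ij}$. Consider the family $\mathcal F$ of subspaces $f\Pi_{ij}$, indexed by the pairs $ij$ and the cosets $fF_{ij}$ in $F$. We claim that the boundaries of distinct members meet only in $S$.

To compare $\Pi_{ij}$ with $f\Pi_{i'j'}$, we may take $f$ shortest in $F_{ij}fF_{i'j'}$. If $f=1$, the boundaries meet in the endpoints of one of the three geodesics. Otherwise $f$ begins with a power of $z_k$ and ends with a power of $z_{k'}$. Then $f\partial\Pi_{i'j'}\subset U_k$, which misses $\partial\Pi_{ij}$. This proves the claim.

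The group $F_{ij}$ acts cocompactly on $\partial\Pi_{ij}\setminus S$, and $F$ acts properly outside $S$. So the boundaries of the members of $\mathcal F$ form a locally finite family outside $S$. The rays in $\Pi_{ij}$ that leave $C_{ij}$ orthogonally form a compact set modulo $F_{ij}$, and they end in $\partial\Pi_{ij}\setminus S$. Hence there is a constant $\kappa$ such that the Gromov products satisfy
\begin{equation}\label{eq:gromov}
(x\mid y)_p\le\kappa
\end{equation}
whenever $x$ lies on such a ray starting at $p$, and $y$ lies in $C$ or in a member of $\mathcal F$ other than $\Pi_{ij}$.

Fix $D\gg\kappa$. Only finitely many double cosets $F_{ij}eF_{ij}$ in $E^0_{ij}$ satisfy $d(C_{ij},eC_{ij})<D$. Quasiconvex subgroups of closed hyperbolic $3$-manifold groups are separable~\cite{Agol2}. We can thus choose $E_{ij}\supset F_{ij}$, of finite index in the given subgroup, so that $d(C_{ij},eC_{ij})\ge D$ for all $e\in E_{ij}\setminus F_{ij}$. In particular, $F_{ij}$ is malnormal in $E_{ij}$.

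Write $g\in T$ as a reduced word $f_0e_1f_1\cdots e_nf_n$, where $f_a\in F$ and each $e_a$ lies in some $E_{ij}\setminus F_{ij}$. Join a base point $o\in C$ to $go$ by a path that alternates between two kinds of segments: geodesics in translates of $C$, and the translates of the common perpendiculars from $C_{ij}$ to $e_aC_{ij}$. The perpendiculars have length at least $D$.

Since the word is reduced, consecutive perpendiculars lie in distinct members of a translate of $\mathcal F$. By~\eqref{eq:gromov}, two consecutive perpendiculars and the segment between them form a $(1,4\kappa)$-quasigeodesic. For large $D$, the local-to-global principle makes the whole path a quasigeodesic with uniform constants.

The groups $F$ and $E_{ij}$ act cocompactly on $C$ and $\Pi_{ij}$, so the length of the path bounds the word length of $g$ linearly. The orbit map of $T$ is therefore a quasi-isometric embedding. As $T$ is torsion-free, it injects into $\Lambda$.
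\end{proof}

\subsection{Filling the cusps}
\begin{proof}[Proof of Proposition~\ref{prop:block}]
Let $\phi\colon\Lambda\to\ZZ$ be the fibration class, let $P_a\simeq\ZZ^4$ be the cusp groups, and let $T_0<\Lambda$ be given by Lemma~\ref{lem:comb}. For a positive integer $n$, let $N_a$ be the group of $n$-th powers in $P_a\cap\ker\phi\simeq\ZZ^3$, and put $\overline\Lambda=\Lambda/\langle\!\langle N_a\rangle\!\rangle$. If $n$ is sufficiently large and divisible, the following hold.
\begin{itemize}
\item The groups $P_a/N_a$ embed in $\overline\Lambda$, by the Dehn filling theorem~\cite{Osin}.
\item $\overline\Lambda$ is hyperbolic and virtually compact special. This is the relative special quotient theorem~\cite{Wise,Einstein}, which applies when the filling kernels lie in suitable finite-index subgroups of the $P_a$ and the quotients $P_a/N_a$ are virtually cyclic.
\item $T_0$ embeds in $\overline\Lambda$ as a quasiconvex subgroup. Indeed, it is relatively quasiconvex and contains no parabolics, so it survives all long fillings~\cite{AGM,MMP}.
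\end{itemize}

Let $H_1<\overline\Lambda$ be torsion-free of finite index. Apply Lemma~\ref{lem:comb} again, this time inside the intersections of the previous groups $E_{ij}$ with the preimage of $H_1$. The new group $T$ is convex cocompact and lies in $T_0$, so it embeds quasiconvexly in $H_1$.

Only finitely many double cosets $ThT$ in $H_1$ have $T\cap hTh^{-1}$ infinite, and $T$ is separable~\cite{HW}. Hence $T$ is malnormal in some subgroup $H<H_1$ of finite index (compare~\cite{HrW}). This gives (2)--(4).

For (1), we argue as in~\cite{IMM}. The preimage of $H$ in $\Lambda$ defines a fibered finite cover of $\HH^5/\Lambda$. Since $H$ is torsion-free, the boundary $3$-tori of its fiber carry exactly the conjugates of the $N_a$. Coning these tori off in every fiber gives a mapping torus with compact fiber and fundamental group $H$. For large $n$, the tori have no closed geodesics of length at most $2\pi$ in a fixed system of disjoint cusp sections. The filled space is then locally $\mathrm{CAT}(-1)$ by Fujiwara--Manning~\cite{FM}. So it is aspherical, and so is its fiber.
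\end{proof}

We call $H$, the $E_{ij}$ and the $Z_i$ the \emph{local groups}. They are all $L^2$-acyclic, and they can be made to fiber simultaneously.

\begin{lemma}\label{lem:simul}
There are a finite-index subgroup $H_0<H$ and a character $\phi_0\colon H_0\to\ZZ$ with the following property. On the intersection of $H_0$ with any conjugate of a local group, $\phi_0$ is non-zero and has kernel of type $\mathrm F_\infty$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:generic} to the character in Proposition~\ref{prop:block}(1), and rescale. By Theorem~\ref{thm:sigma}(3), the kernel in $H_0$ is still finitely presented and of type $\FP$. The kernels in the $3$-manifold groups are finitely generated, so they are surface groups by Stallings' fibration theorem. The kernels in the cyclic groups are trivial.
\end{proof}

\section{Groups modeled on a $2$-complex}

\subsection{The construction}
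Let $Y$ be a simplicial complex whose vertices are colored by $\{1,2,3\}$, with distinct colors at the ends of each edge. Any barycentric subdivision of a $2$-complex is of this kind.

To each simplex $\sigma$ we attach a copy $G_\sigma$ of $Z_i$, $E_{ij}$ or $H$, according to its colors, and we set $G_\varnothing=1$. Let $G_Y$ be the colimit of these groups. For a single simplex, $G_{\partial\sigma}$ is $1$, $Z_i*Z_j$ or $T$. Forgetting everything but the colors gives the \emph{folding map} $\pi\colon G_Y\to H$.

Choose finite classifying spaces for the local groups, with compatible inclusions. Let $B_\sigma$ be the copy belonging to $\sigma$, with $B_\varnothing$ a point. Define $K_Y$ as the homotopy colimit of the $B_\sigma$ over all simplices, including the empty one. We use two decompositions of this space.
\begin{enumerate}[label=(K\arabic*)]
\item If $Y$ is obtained from $Y_0$ by adding one simplex $\sigma$, then $K_Y$ is obtained from $K_{Y_0}$ by attaching the mapping cylinder of $K_{\partial\sigma}\to B_\sigma$.
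\item $K_Y=\Cone(Y)\cup_YK_Y^\circ$, where $K^\circ_Y$ is the homotopy colimit over the non-empty simplices. The space $K_Y^\circ$ is assembled from pieces $B_\sigma\times(\text{cell})$ with $\sigma\ne\varnothing$.
\end{enumerate}
Let $X_Y$ be the universal cover of $K_Y$, and let $X_Y^\circ$ be the preimage of $K_Y^\circ$.

We also need an equivariant variant. If $\til A$ is an infinite cyclic cover of a finite colored complex $A$, then the deck group $\langle t\rangle$ acts on $G_{\til A}$. We can form $G_{\til A}\rtimes\langle t\rangle$, and extend $\pi$ by $\pi(t)=1$.

\begin{prop}\label{prop:hyp}
The space $K_Y$ is aspherical, with fundamental group $G_Y$. If $A$ is a finite colored complex, then $G_A$ and $G_{\til A}\rtimes\langle t\rangle$ are torsion-free, hyperbolic and virtually compact special.
\end{prop}
\begin{proof}
Add the simplices one at a time. The folding map is injective on $G_{\partial\sigma}$, so $G_{\partial\sigma}$ injects into $G_{Y_0}$. It also injects into $G_\sigma$. Thus
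\[
G_Y=G_{Y_0}*_{G_{\partial\sigma}}G_\sigma,
\]
and (K1) exhibits $K_Y$ as a graph of aspherical spaces with $\pi_1$-injective edge space. This proves the first claim for finite $Y$, and the general case follows by taking unions. In the same way, $G_{\til A}\rtimes\langle t\rangle$ is built from $\langle t\rangle$ by one such amalgam for each simplex of $A$.

Since $\pi$ maps $G_{\partial\sigma}$ isomorphically onto an undistorted subgroup of $H$, the edge group is undistorted in both factors and in the amalgam. It is also malnormal in $G_\sigma$. The amalgam is therefore hyperbolic~\cite{BF,KM}. A hyperbolic amalgam of virtually compact special hyperbolic groups along a quasiconvex subgroup is virtually compact special, by Wise's hierarchy theorem~\cite[Theorem~13.3]{Wise}.
\end{proof}

\subsection{Recovering the complex}
The next two lemmas show that the complex remains visible in homology and in homotopy.

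\begin{lemma}\label{lem:homology}
Let $G=G_{\til A}\rtimes\langle t\rangle$, where $\til A$ is connected and $H_2(\til A)=0$. Let $V$ be a $G$-module with $H_*(G_\sigma;V)=0$ for all $\sigma\ne\varnothing$. Then, for all $i$,
\[
H_i(G;V)\simeq\Tor^{\ZZ[t^{\pm1}]}_{i-2}\big(V,H_1(\til A)\big).
\]
\end{lemma}
\begin{proof}
The group $G$ acts on the contractible space $X_{\til A}$, so $H_*(G;V)$ is the equivariant homology of this space. The equivariant homology of $X^\circ_{\til A}$ vanishes, because by (K2) it has a finite filtration with layers computed by the groups $H_*(G_\sigma;V)$.

The rest of $X_{\til A}$ is a single orbit of open cones, with stabilizer $\langle t\rangle$. By excision, $H_*(G;V)$ is the $\langle t\rangle$-equivariant homology of the pair $(\Cone(\til A),\til A)$. The only integral homology of this pair is $H_1(\til A)$, in degree $2$.
\end{proof}

Now let $Y$ be finite, and fix a lift $x\in X_Y$ of the cone point. For a subcomplex $Y'\subset Y$, the proof of Proposition~\ref{prop:hyp} shows that $G_{Y'}$ injects into $G_Y$. We identify $X_{Y'}$ with the lift of $K_{Y'}$ through $x$.

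\begin{lemma}\label{lem:retract}
There is a continuous map $r\colon X_Y\setminus\{x\}\to Y$ such that $r(X_{Y'}\setminus\{x\})\subset Y'$ for every subcomplex $Y'$.
\end{lemma}
\begin{proof}
Suppose that $Y=Y_0\cup\sigma$ and that $r$ is defined for $Y_0$. By (K1), $X_Y$ is a tree of contractible spaces. It is the union of $X_{Y_0}$ and of contractible branches, each of which meets $X_{Y_0}$ in a translate $W$ of $X_{\partial\sigma}$.

If $x\notin W$, retract the branch onto $W$ and then apply $r$. There is one branch with $x\in W$, namely the one with $W=X_{\partial\sigma}$. Here $r$ maps $W\setminus\{x\}$ into $\partial\sigma$, and by Tietze's theorem it extends to a map from the branch minus $x$ into $\sigma$.

If $\sigma\not\subset Y'$, the required inclusion holds by induction. Otherwise write $Y'=Y_0'\cup\sigma$. The Bass--Serre tree of the splitting of $G_{Y'}$ embeds in that of $G_Y$, since the edge groups agree. So $X_{Y'}$ meets $X_{Y_0}$ in $X_{Y_0'}$, and it only enters branches with $W\subset X_{Y_0'}$. On those branches, $r$ takes values in $Y_0'\cup\sigma$.
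\end{proof}

\section{Examples and applications}

\subsection{Fibering over all fields but not over $\ZZ$}
Let $A$ be a colored triangulation of the presentation complex of $\langle a,s\mid sas^{-1}=a^2\rangle$. Let $\til A$ be the infinite cyclic cover given by the exponent sum in $s$. With a suitable choice of the deck transformation $t$, we have
\[
H_1(\til A)\simeq\ZZ[t^{\pm1}]/(t-2),\qquad H_2(\til A)=0.
\]
Put $G=G_{\til A}\rtimes\langle t\rangle$, and let $\xi\colon G\to\ZZ$ be the projection, which vanishes on all local groups. For a module $V$ as in Lemma~\ref{lem:homology}, we get
\begin{equation}\label{eq:tminus2}
H_2(G;V)=\operatorname{coker}(t-2\colon V\to V),\qquad H_3(G;V)=\ker(t-2\colon V\to V),
\end{equation}
and all other homology groups vanish.

\begin{thm}\label{thm:A}
The group $G$ is torsion-free, hyperbolic and virtually compact special. It has a virtual character whose kernel is of type $\FP$ over every field, so it is $L^2$-acyclic over every field. It has no virtual character with kernel of type $\FP_2$.
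\end{thm}
\begin{proof}
The first sentence is Proposition~\ref{prop:hyp}. For the second, take $H_0$ and $\phi_0$ from Lemma~\ref{lem:simul}, and set
\[
\Gamma=\pi^{-1}(H_0),\qquad\phi=\phi_0\circ\pi+\xi,\qquad V=\widehat{\FF\Gamma}^{\pm\phi}\otimes_{\FF\Gamma}\FF G .
\]
As a $G_\sigma$-module, $V$ is a sum of modules induced from the intersections of $\Gamma$ with conjugates of $G_\sigma$. On these intersections, $\phi$ is non-zero and has kernel of type $\mathrm F_\infty$. So $H_*(G_\sigma;V)=0$.

Every conjugate $t'$ of $t$ lies in $\Gamma$ and has $\phi(t')=1$. Over a field, $t'-2$ is therefore a unit in both Novikov rings, and $t-2$ acts invertibly on $V$. By~\eqref{eq:tminus2}, $H_*(\Gamma;\widehat{\FF\Gamma}^{\pm\phi})=H_*(G;V)=0$. Hence $\ker\phi$ is of type $\FP$ over $\FF$.

Suppose now that some virtual character has kernel of type $\FP_2$. Apply Lemma~\ref{lem:generic} to it, with the family consisting of the local groups and $\langle t\rangle$. By Theorem~\ref{thm:sigma}(3), we obtain a finite-index subgroup $\Gamma'$ and a character $\psi\colon\Gamma'\to\ZZ$ such that:
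\begin{enumerate}[label=(\alph*)]
\item $\ker\psi$ is of type $\FP_2$;
\item on the intersection of $\Gamma'$ with any conjugate of a local group, $\psi$ is non-zero and has kernel of type $\FP$ over $\QQ$;
\item $\psi(t^n)=b\ne0$, where $n$ is the least positive integer with $t^n\in\Gamma'$.
\end{enumerate}
Let $\CC_2$ be the completion of an algebraic closure of $\QQ_2$. Choose $z\in\CC_2$ transcendental over $\QQ$ with $|z|^b=|2|^n$, and choose $w\in\CC_2$ with $w^n=2^nz^{-b}$. Then $|z|\ne1$ and $|w|=1$. Define
\[
\rho\colon\Gamma'\to\CC_2^\times,\qquad\rho(\gamma)=z^{\psi(\gamma)}w^{\xi(\gamma)},
\]
and let $V$ be the finite-dimensional representation of $G$ induced from $\rho$. We compute $H_2(G;V)=H_2(\Gamma';\rho)$ in two ways.

On each subgroup in (b), $\rho$ equals $z^\psi$. The kernel of $\psi$ there has finite-dimensional rational homology, so the monodromy has algebraic eigenvalues. As $z$ is transcendental, the Wang sequence shows that this subgroup has no homology with coefficients in $\rho$. Thus $H_*(G_\sigma;V)=0$, and~\eqref{eq:tminus2} applies. Since $\rho(t^n)=2^n$, the number $2$ is an eigenvalue of $t$ on $V$. Hence $H_2(G;V)\ne0$.

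On the other hand, $|\rho(\gamma)|=|z|^{\psi(\gamma)}$, and integers have $2$-adic absolute value at most $1$. For one choice of sign, every series in $\widehat{\ZZ\Gamma'}^{\pm\psi}$ therefore converges under $\rho$. This extends $\rho$ to a ring homomorphism $\widehat{\ZZ\Gamma'}^{\pm\psi}\to\CC_2$. By (a) and Theorem~\ref{thm:sigma}(2), we get $H_2(\Gamma';\rho)=0$, a contradiction.
\end{proof}

\begin{remark}
The factor $t-2$ is visible in the twisted $L^2$-Euler characteristic. Restrict the character $\phi$ above to a compact special subgroup $\Gamma_1<\Gamma$ of finite index, and use additivity along the decomposition in Lemma~\ref{lem:homology}. By Proposition~\ref{prop:obstr}, the contributions of the local groups do not depend on the field. The cones contribute $[G:\Gamma_1]$ times the degree of the Laurent polynomial $t-2$, which is $1$ over $\QQ$ and $0$ over $\FF_2$. So
\[
\chi^{(2)}(\Gamma_1;\phi;\QQ)-\chi^{(2)}(\Gamma_1;\phi;\FF_2)=[G:\Gamma_1].
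\]
\end{remark}

\subsection{A virtual Bestvina--Brady theorem}

\begin{thm}\label{thm:B}
Let $A$ be a finite connected colored complex.
\begin{enumerate}[label=(\arabic*)]
\item If $A$ is acyclic, then $G_A$ has a virtual character with kernel of type $\FP$. If $H_1(A)=0$, it has one with kernel of type $\FP_2$.
\item $G_A$ has a virtual character with finitely presented kernel if and only if $A$ is simply connected.
\end{enumerate}
\end{thm}
\begin{proof}
Let $K$ be the kernel of $\phi_0\circ\pi$ on $\pi^{-1}(H_0)$. It acts freely on $X_A^\circ$. The character is non-zero on the stabilizer of every lifted piece in (K2), so there are only finitely many $K$-orbits of pieces. By Lemma~\ref{lem:simul}, their stabilizers in $K$ are of type $\mathrm F_\infty$. Hence $X_A^\circ/K$ is homotopy equivalent to a complex with finite skeleta.

The contractible space $X_A$ is obtained from $X^\circ_A$ by coning off disjoint copies of $A$. So $X_A^\circ$ is connected, and it is acyclic, has trivial $H_1$, or is simply connected whenever $A$ has the same property. Accordingly, $K$ is of type $\FP$, of type $\FP_2$, or finitely presented. This proves (1) and one half of (2).

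Conversely, suppose that some virtual character has finitely presented kernel. By Lemma~\ref{lem:generic} and Theorem~\ref{thm:sigma}, there are a finite-index subgroup $\Gamma'$ and a character $\psi\in\Sigma^2(\Gamma')$ whose restriction to each $\Gamma'\cap G_\sigma$ is non-zero and lies in $\Sigma^1$. Let $f$ be a height function for $\psi$ on $X_A$. For each simplex $\sigma$, the group $\Gamma'\cap G_\sigma$ acts freely and cocompactly on the contractible subspace $X_\sigma$. Choose one constant $c$ that serves for $\Sigma^2(\Gamma')$ and for all the $\Sigma^1$ conditions.

Let $v_0,v_1,\dots,v_n=v_0$ be an edge loop in $A$, and fix $a>f(x)+2c$. Choose points $p_i\in X_{v_i}$ with $f(p_i)\ge a$ and $p_n=p_0$. Join $p_i$ to $p_{i+1}$ by a path in $X_{[v_i,v_{i+1}]}\cap\{f\ge a-c\}$. The resulting loop contracts in $\{f\ge a-2c\}$, a set that does not contain $x$.

Now apply the map $r$ of Lemma~\ref{lem:retract}. It sends $p_i$ to $v_i$, and the $i$-th path into the edge $[v_i,v_{i+1}]$. The image of our loop is thus homotopic to the given edge loop, which is therefore null-homotopic in $A$.
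\end{proof}

\begin{cor}\label{cor:undec}
\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item There is a hyperbolic, compact special group with a character whose kernel is of type $\FP$, but with no virtual character whose kernel is finitely presented.
\item No algorithm decides, from a presentation of a hyperbolic, virtually compact special group, whether some virtual character has finitely presented kernel. This remains true for groups known to have a virtual character with kernel of type $\FP_2$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), let $A$ be a $2$-dimensional spine of the Poincar\'e homology sphere, and pass to a suitable finite-index subgroup of $G_A$.

For (2), the groups of Proposition~\ref{prop:block} are fixed once and for all, so a presentation of $G_A$ can be computed from $A$. Triviality is undecidable for finitely presented groups, by the Adian--Rabin theorem. Since abelianizations are computable, it is also undecidable for perfect groups. Apply Theorem~\ref{thm:B} to their presentation complexes.
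\end{proof}

\begin{remark}
The proof of the converse in Theorem~\ref{thm:B}(2) also applies to a right-angled Artin group on a connected flag complex $L$. Take for $r$ the geodesic projection onto the link of a vertex in the universal cover of the Salvetti complex, followed by the natural map to $L$. With~\cite{BB}, it follows that such a group has a virtual character with finitely presented kernel only if it already has such a character. This is a homotopical counterpart of the homological results in~\cite{FHL}.
\end{remark}

\subsection{Manifolds}
\begin{cor}\label{cor:mfd}
In every sufficiently high dimension, there are a compact aspherical manifold with boundary and a closed manifold which have hyperbolic, virtually compact special fundamental group and are $L^2$-acyclic over every field, but do not virtually fiber over the circle.
\end{cor}
\begin{proof}
Let $N$ be a regular neighborhood of a finite classifying space for the group $G$ of Theorem~\ref{thm:A}, embedded in a Euclidean space with codimension at least $3$. Then $\pi_1(\partial N)=\pi_1(N)=G$. The manifold $N$ is $L^2$-acyclic over every field. So is $\partial N$, by Poincar\'e--Lefschetz duality and the exact sequence of the pair. A fibration of a finite cover of either manifold would give a virtual character of $G$ with finitely presented kernel.
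\end{proof}

\section{Final remarks}

Our results separate three conditions on a hyperbolic special group: having a virtual character with kernel of type $\FP$ over all fields, having one with kernel of type $\FP$ over $\ZZ$, and having one whose kernel is moreover finitely presented. The first is decided by $L^2$-Betti numbers~\cite{FIK}. The second is not, and the third is not decided by the integral Novikov homology either. So a proof that odd-dimensional hyperbolic manifolds virtually fiber cannot rest on hyperbolicity, specialness and $L^2$-acyclicity alone.

We do not know whether a \emph{closed aspherical} manifold with special fundamental group can be $L^2$-acyclic over every field without virtually fibering. The reflection group trick does not settle this, since our arguments give no control over the new characters of the larger group.

In dimension $5$, Theorem~\ref{thm:crit} reduces the homological part of this problem to a comparison of integers. A closed aspherical $5$-manifold with special fundamental group has a virtual character with kernel of type $\FP$ exactly when, on some rationally fibered class of a finite cover, the twisted $L^2$-Euler characteristic is defined over all prime fields and does not depend on the field. Formula~\eqref{eq:oki} suggests running the experiments of~\cite{Chen} in positive characteristic to look for such classes.

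\end{document}
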